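\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{mainthm}{Theorem}
\newtheorem*{conj}{Regularity conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cExt}{\mathcal{E}xt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ext}{Ext}
\title[Regularity and isolated singularities]{Castelnuovo regularity for varieties\\ with isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
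\maketitle

\section{Introduction}

Throughout, $X\subset\PP^r$ is a reduced, irreducible, non-degenerate complex projective variety, of dimension $n$, degree $d$ and codimension $e=r-n$. It is called \emph{$t$-normal} when every section of $\cO_X(t)$ is the restriction of a form of degree $t$. Its \emph{regularity} $\reg(X)$ is the least $m$ with $H^i(\mathcal I_X(m-i))=0$ for all $i>0$. Thus, for $t\ge0$, the inequality $\reg(X)\le t+1$ means that $X$ is $t$-normal and $\cO_X$ is $t$-regular. The regularity bounds the degrees of the equations of $X$ and of their syzygies.

\begin{conj}[\cite{EG}, \cite{GLP}]
$\reg(X)\le d-e+1$.
\end{conj}

For \emph{smooth} $X$, Kwak \cite{K1} proved that $\reg(X)\le d-e+2$ if $n=3$ and $\reg(X)\le d-e+5$ if $n=4$. Some hypothesis on the singularities is necessary for the conjecture. In general no polynomial in $d$ bounds the regularity \cite{MP}, and there are counterexamples among surfaces \cite{HK}, where the singular locus is at most a curve.

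We show that smoothness can be replaced in Kwak's theorem by finiteness of the singular locus. We also lower the constants and extend the result to every dimension.

\begin{mainthm}
Suppose that $n\ge3$ and that $X$ has only finitely many singular points.
\begin{enumerate}
\item[(i)] If $n=3$, then $\reg(X)\le d-e+2$. If moreover $X$ is locally Cohen--Macaulay, then $\reg(X)\le d-e+1$.
\item[(ii)] If $n=4$, then $\reg(X)\le d-e+4$. If moreover $X$ is locally Cohen--Macaulay, then $\reg(X)\le d-e+2$.
\item[(iii)] For every $n$ there is a constant $C_n$, depending only on $n$, such that
\[
\reg(X)\le d-e+1+C_n .
\]
One can take $C_n=\binom{n-1}{2}$ for $n\le14$, and $C_n=\binom{(n+1)^n+n-2}{2}$ in general.
\end{enumerate}
\end{mainthm}

Apart from the two Cohen--Macaulay statements, nothing is assumed about the singular points. They may be non-normal, and their number, multiplicities and embedding dimensions are unrestricted. The second bound in (i) is the conjectured one, and is attained by varieties of minimal degree. In the other cases we do not reach the conjectured bound. We miss it by $1$ for arbitrary threefolds with isolated singularities and for Cohen--Macaulay fourfolds with isolated singularities.

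Lazarsfeld's method of generic projection adds $a-2$ to the bound for each form of degree $a\ge3$ that is needed to separate the fibers. At a singular point there is no limit to the number or the degrees of these forms. We therefore generate the fibers only outside a finite set (\S2). The missing forms are then produced, with no further increase of the degree, by differentiating with respect to the center of projection (\S3). Part (iii) is proved in \S4, and it contains the first statements of (i) and (ii). The Cohen--Macaulay case is treated in \S5.

The earlier results closest to ours are the following.

\smallskip
0.1 Curves and surfaces. The conjecture holds for all integral curves \cite{GLP}. For smooth surfaces it is due to Lazarsfeld \cite{L1}, after work of Pinkham \cite{P}. Niu \cite{N} extended it to normal surfaces with certain mild singularities.

\smallskip
0.2 Threefolds. Kwak's proof develops an argument of Greenberg \cite{G}. Niu and Park \cite{NP} obtained the bound $d-e+2$ for threefolds with rational singularities. That hypothesis controls the fibers of the projection at the singular points, and no such control is available here. See also Remark \ref{rem:rational}.

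\smallskip
0.3 Higher dimensions. Kwak \cite{K2} treated smooth fivefolds and sixfolds. For smooth varieties with $n\le14$, the constant $\binom{n-1}{2}$ is due to Chiantini, Chiarli and Greco \cite{CCG}. The bounds of \cite{BEL} and \cite{KP} hold for smooth varieties of any dimension, but the coefficient of $d$ in them is $\min\{e,n+1\}$ and $n$, respectively.

\section{Basic background}

We collect two facts on cohomology and two on the fibers of projections.

\begin{lemma}\label{lem:wedge}
Let $G$ be a $0$-regular coherent sheaf on a projective space, locally free outside a set of dimension at most $1$. Then every $\Lambda^iG$ is $0$-regular.
\end{lemma}

\begin{proof}
There is a resolution $L_\bullet\to G$ in which $L_p$ is a sum of copies of $\cO(-p)$ \cite[\S1.8]{L2}. Let $G'$ be $0$-regular. Then $L_p\otimes G'$ is $p$-regular, and the higher homology of $L_\bullet\otimes G'$ has support of dimension at most $1$. The hypercohomology spectral sequences show that $G\otimes G'$ is $0$-regular. Hence so is $G^{\otimes i}$, and so is its direct summand $\Lambda^iG$.
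\end{proof}

\begin{lemma}\label{lem:kodaira}
Suppose that $\Sing X$ is finite and $n\ge2$, and let $\omega_X$ be the dualizing sheaf. Then $H^i(\omega_X(t))=0$ for $i,t>0$, and $h^n(\omega_X)=1$.
\end{lemma}

\begin{proof}
Let $f:\widetilde X\to X$ be a resolution. Both statements hold for $f_*\omega_{\widetilde X}$, by the Grauert--Riemenschneider and Kawamata--Viehweg theorems. This is a subsheaf of finite colength of $\omega_X$.
\end{proof}

\begin{theorem}[Mather]\label{thm:mather}
Let $W\subset\PP^r$ be a smooth locally closed subvariety of dimension $n$, and let $W\to\PP^m$, $m>n$, be a general linear projection.
\begin{enumerate}
\item[(a)] At distinct points of one fiber, the images of the differentials are in general position: the codimension of their intersection is the sum of their codimensions.
\item[(b)] Let $n\le14$ and $m=n+1$. The locus over which the fiber has length at least $\mu$ has codimension at least $\mu$ in $\PP^m$. Over a general point of a component of codimension $\mu$, the fiber consists of $\mu$ reduced points.
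\end{enumerate}
\end{theorem}

\begin{proof}
See \cite{Ma1}, \cite{Ma2}, and compare \cite[Theorem 1.4]{K1}. Mather's transversality theorem does not require $W$ to be compact.
\end{proof}

For $n>14$ we need some bound on the length that depends only on $n$. Ran \cite{R} gives a much better one for smooth projective varieties. We include a short proof that applies to the smooth locus of a singular variety. Its first step is Teissier's idealistic Bertini theorem \cite{T}. Its second step is the device of Mather \cite{Ma1} and Beheshti--Eisenbud \cite{BE}.

\begin{proposition}\label{prop:length}
Let $X\to\PP^{n+1}$ be a general projection. Every fiber disjoint from $\Sing X$ has length at most $(n+1)^n$.
\end{proposition}

\begin{proof}
Let $W$ be the smooth locus of $X$. Consider a linear space $L=\{x_1=\dots=x_{n+1}=0\}$ such that $\Gamma=X\cap L$ is finite and contained in $W$. Let $I\subset\cO_W$ be the ideal of $\Gamma$. On $W\times\PP^n$, with coordinates $a_\alpha$ on the second factor, put $f=\sum a_\alpha x_\alpha$. Let $\mathfrak j$ be the ideal generated locally by $f$ and its first derivatives. In local coordinates $z_i$ on $W$, it is generated by $I$ and the functions $\sum_\alpha a_\alpha\,\partial x_\alpha/\partial z_i$. With a bar denoting integral closure, set
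\[
\mathcal T=\Bigl\{\beta\in\cO_W(1)^{n+1}:\ \sum a_\alpha\beta_\alpha\in\overline{\mathfrak j}\Bigr\},
\qquad C=\cO_W(1)^{n+1}/\mathcal T .
\]
Then $C$ is an $\cO_\Gamma$-module.

\emph{Step 1.} Let $L$ vary in a smooth subvariety $Z$ of the Grassmannian, with local parameters $\tau$. We claim that $\partial x/\partial\tau\in\mathcal T$ on a dense open subset of $Z$.

Form the relative ideal $\mathfrak j$ on $W\times\PP^n\times Z$, and take a resolution on which it defines a divisor $\sum m_kD_k$. After shrinking $Z$, each $D_k$ dominates $Z$. Near a general point of $D_k$, lift $\partial/\partial\tau$ to a vector field $\xi$ tangent to $D_k$. As $f\in\mathfrak j$, the function $\xi f$ vanishes to order at least $m_k$ along $D_k$. By the chain rule, $\xi f\equiv\partial f/\partial\tau$ modulo $\mathfrak j$. So $\partial f/\partial\tau$ is integral over $\mathfrak j$, and this relation restricts to each fiber over $Z$. This proves the claim.

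By noetherian induction, the spaces $L$ under consideration fall into finitely many smooth strata $Z$ such that $T_LZ\subset H^0(\cO_L(1))^{n+1}$ maps to zero in $C$ for every $L\in Z$.

\emph{Step 2.} Let $\Lambda$ be a general center, and let $L\in Z$ contain $\Lambda$ as the hyperplane $x_0=0$. Apply generic smoothness to the map $(\Lambda\subset L)\mapsto\Lambda$. It shows that $T_LZ\to H^0(\cO_\Lambda(1))^{n+1}$ is onto, that is,
\[
H^0(\cO_L(1))^{n+1}=T_LZ+x_0\,\CC^{n+1}.
\]
Hence the image of $x_0\CC^{n+1}$ in $C$ is stable under multiplication by $y/x_0$ for every linear form $y$. These functions generate $\cO_\Gamma$, so the image is all of $C$. If $\ell_p$ is the length of $C$ at $p\in\Gamma$, it follows that $\sum\ell_p\le n+1$.

\emph{Step 3.} We have $\mathfrak m_p^{\ell_p}\subset\overline{\mathfrak j}$ along $\{p\}\times\PP^n$. Take any formal arc in $W$ through $p$. Along it, the $n$ linear equations $\sum_\alpha a_\alpha\,\partial x_\alpha/\partial z_i=0$ in $n+1$ unknowns have a nonzero solution. This solution lifts the arc to $W\times\PP^n$, and on the lifted arc $\mathfrak j$ and $I$ have the same order. By the valuative criterion, $\mathfrak m_p^{\ell_p}\subset\overline{I_p}$. The colength of $I_p$ is at most its multiplicity, which is therefore at most $\ell_p^n$. Summing over $p$ finishes the proof.
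\end{proof}

\section{Lazarsfeld's construction without surjectivity}

From now on $\Sing X$ is finite and $n\ge3$. A hypersurface has regularity $d$, so we assume that $e\ge2$. Let $S_j=H^0(\cO_{\PP^r}(j))$. Choose general linear forms $x_0,\dots,x_{n+1}$, and a complement $V\subset S_1$ to their span, so that $\dim V=e-1$. The $x_i$ cut out a center $\Lambda$ and define a finite map
\[
\pi:X\longrightarrow P=\PP^{n+1},
\]
birational onto a hypersurface of degree $d$. We write $\cO=\cO_P$ and put
\[
\Sigma=\pi(\Sing X),\qquad \cB=\pi_*\cO_X,\qquad
\cB_j=\operatorname{Im}\bigl(S_j\otimes\cO(-j)\to\cB\bigr).
\]
The $\cB_j$ form an increasing filtration that exhausts $\cB$, and $\cB_j$ is also the image of
\[
F_j=\bigoplus_{i=0}^jS^i(V)\otimes\cO(-i).
\]
By Nakayama's lemma, $\Supp(\cB/\cB_j)$ is the set of points whose fiber is not $j$-normal.

Call $F=F_1\oplus\bigoplus_i\cO(-a_i)$ \emph{admissible} if all $a_i\ge2$ and each $\cO(-a_i)$ is mapped to $\cB$ by a form of degree $a_i$. We do not require $F\to\cB$ to be onto. Denote its kernel, image and cokernel by $E$, $\cB_F$ and $Q$. Define the coherent sheaf
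\[
G=\cExt^1\bigl([F\to\cB],\cO\bigr)(-2),
\]
where $\cB$ is placed in degree $0$. Duality for $\pi$ gives $\cExt^1(\cB,\omega_P)=\pi_*\omega_X$, and hence an exact sequence
\begin{equation}\label{eq:G}
0\to F^*(-2)\to G\to\pi_*\omega_X(n)\to0 .
\end{equation}
So $G$ has the same rank $\rho$ as $F$, and
\begin{equation}\label{eq:c}
c:=c_1(G)=d-e-1+\sum_i(a_i-2).
\end{equation}
Outside $\Sigma\cup\Supp Q$, the sheaf $E$ is locally free and $G=E^*(-2)$.

The next lemma is the analogue of \cite[Lemma 2.1]{L1}.

\begin{lemma}\label{lem:Greg}
$G$ is $0$-regular.
\end{lemma}

\begin{proof}
For $0<i<n$ we have $H^i(G(-i))=0$ by \eqref{eq:G} and Lemma \ref{lem:kodaira}. For $i=n+s$ with $s\in\{0,1\}$, the relevant connecting map of \eqref{eq:G} is the composite
\[
H^n(\omega_X(-s))\xrightarrow{\ \alpha\ }\Ext^{n+1}(\cB(s),\omega_P)=H^0(\cO_X(s))^*
\xrightarrow{\ \beta\ }H^0(F(s))^*=S_s^* .
\]
Here $\alpha$ is the edge map of the local-to-global spectral sequence. It is onto, because $\cExt^p(\cB,\omega_P)$ has finite support for $p\ge2$ and vanishes for $p=n+1$.

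For $s=1$ the map $\beta$ is onto, as $X$ is non-degenerate. This gives $H^{n+1}(G(-n-1))=0$. For $s=0$ all three spaces have dimension one and $\beta\alpha$ is bijective. This gives $H^n(G(-n))=0$.
\end{proof}

Suppose that $\dim\Supp Q\le1$. As $\cB$ is pure of codimension one, $E$ is reflexive, and so $E(2)=G^*$. Taking determinants, we obtain maps
\begin{equation}\label{eq:det}
\Lambda^\rho G\to\cO(c),\qquad \Lambda^{\rho-1}G\to G^*(c)=E(c+2).
\end{equation}
Both are isomorphisms outside $\Sigma\cup\Supp Q$. Let $J\subset\cO$ be the ideal such that $J(c)$ is the image of the first map.

\begin{lemma}\label{lem:main}
Let $F$ be admissible, with $\dim\Supp Q\le1$.
\begin{enumerate}
\item[(a)] $J\cB\subset\cB_F$, and $H^1(J(t))=0$ for $t\ge c-1$.
\item[(b)] $H^1(\cB_F(t))=0$ for $t\ge c$.
\item[(c)] If $Q$ has finite support and $t\ge c+1$, then $\cO_X$ is $t$-regular, and every section of $\cB_F(t)$ is the restriction of a form.
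\end{enumerate}
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:wedge} and \ref{lem:Greg}, the sources of the maps \eqref{eq:det} are $0$-regular. The kernels and cokernels of these maps have support of dimension at most $1$. This gives the vanishing in (a), and also
\begin{equation}\label{eq:E}
H^i(E(t))=0\qquad\text{for } t\ge c+2-i
\end{equation}
when $i\ge2$. If $Q$ has finite support, then so have these kernels and cokernels, and \eqref{eq:E} holds for $i=1$ too.

Now use $0\to E\to F\to\cB_F\to0$. For $1\le i\le n$ the group $H^i(\cB_F(t))$ embeds in $H^{i+1}(E(t))$, which proves (b). If $Q$ has finite support, $H^i(\cB_F(t))$ also maps onto $H^i(\cO_X(t))$. In that case $H^0(F(t))\to H^0(\cB_F(t))$ is onto for $t\ge c+1$. This proves (c).

The inclusion $J\cB\subset\cB_F$ is Cramer's rule. Work locally and omit the twists. Given a germ $b$ of $\cB$, map $F^+=F\oplus\cO$ to $\cB$ using $b$, and form $E^+$ and $G^+$. There is an exact sequence $0\to\cO\to G^+\to G\to0$, whose first term is generated by the projection $g_0$ of $F^+$ onto $\cO$. Lift germs $g_1,\dots,g_\rho$ of $G$ to $G^+$. The map $g\mapsto\det(g,g_1,\dots,g_\rho)$ is an element of $(G^+)^*=E^+$, that is, a relation between $b$ and the generators of $\cB_F$. The coefficient of $b$ in this relation is its value on $g_0$, which is the determinant of $g_1,\dots,g_\rho$ in $G$.
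\end{proof}

\section{Moving the center of projection}

For $j,t\ge1$, consider the following statement.

\medskip
\noindent$(\mathrm P_{j,t})$\quad \emph{For a general center, every section of $\cB_j(t)$ is the restriction of a form of degree $t$.}
\medskip

The restrictions of forms make up a subspace of $H^0(\cO_X(t))$ that does not depend on the center. We can therefore differentiate $(\mathrm P_{j,t})$. The same principle lies behind the Borel-invariance of generic initial ideals (see \cite{Gr}).

\begin{lemma}\label{lem:diff}
Assume $(\mathrm P_{j,t})$, and let the center be general. Let $\sigma\in H^0(\cB_j(t))$, $y\in S_1$ and $0\le i\le n+1$. Then there is a section $\sigma'\in H^0(\cB_{j+1}(t))$ which is the restriction of a form and has the following property. If, near a point of $P$,
\[
\sigma\equiv\sum_\nu a_\nu p_\nu \pmod{\cB_{j-1}(t)}
\]
with $p_\nu\in S_j$ and with germs $a_\nu$ of $\cO(t-j)$, then near that point
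\[
\sigma'\equiv y\sum_\nu\frac{\partial a_\nu}{\partial x_i}\,p_\nu\pmod{\cB_j(t)} .
\]
\end{lemma}

\begin{proof}
Let $u=(x_0,\dots,x_{n+1})$ vary in a dense open set $U\subset S_1^{n+2}$, and form the sheaves $\cB_j\subset\cB$ on $U\times P$. There is a surjection
\[
\Phi=\bigl(S_j\otimes\cO(-j)\bigr)\oplus\bigl(S_{j-1}\otimes\cO(1-j)\bigr)\longrightarrow\cB_j .
\]
Shrink $U$ so that $\cB$ and $\cB/\cB_j$ are flat over $U$. Then the formation of $\cB_j$ and of $\ker(\Phi\to\cB_j)$ commutes with base change. We may also assume that the direct image of $\cB_j(t)$ on $U$ is locally free and commutes with base change, and that $(\mathrm P_{j,t})$ holds at every point of $U$.

Now $\sigma$ extends to a family $\sigma(u)\in H^0(\cO_X(t))$ of sections of $\cB_j(t)$, defined near the given point of $U$. Let $\sigma'$ be its derivative in the direction $x_i\mapsto x_i+\varepsilon y$. Each $\sigma(u)$ is the restriction of a form, hence so is $\sigma'$.

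By the base change properties, any local lift of $\sigma$ to $\Phi(t)$ extends to a local lift of the family:
\[
\sigma(u)=\sum_\nu a_\nu(u;x_0,\dots,x_{n+1})\,p_\nu+\sum_\mu b_\mu(u;x_0,\dots,x_{n+1})\,p'_\mu ,
\qquad p'_\mu\in S_{j-1}.
\]
Differentiate this identity at a fixed point of $X$. A dot denotes the derivative in the parameter $u$. We get
\[
\sigma'=\sum_\nu\Bigl(\dot a_\nu+y\frac{\partial a_\nu}{\partial x_i}\Bigr)p_\nu+
\sum_\mu\Bigl(\dot b_\mu+y\frac{\partial b_\mu}{\partial x_i}\Bigr)p'_\mu .
\]
The terms $y(\partial a_\nu/\partial x_i)p_\nu$ lie in $\cB_{j+1}(t)$, and all the others lie in $\cB_j(t)$.
\end{proof}

The following proposition disposes of all the fibers at the singular points.

\begin{proposition}\label{prop:finite}
Assume $(\mathrm P_{j,t})$. If $\cB/\cB_{j-1}$ has finite support and $H^1(\cB_{j-1}(t))=0$, then $X$ is $t$-normal.
\end{proposition}

\begin{proof}
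We first prove $(\mathrm P_{j+1,t})$. The sheaf $(\cB_{j+1}/\cB_j)(t)$ has finite support. Its stalk at a point $q$ is spanned by the classes of elements $y\,a\,p$, where $y\in S_1$, $p\in S_j$ and $a$ is a germ of $\cO(t-j-1)$. Choose indices $l\ne i$ with $x_l(q)\ne0$. Integrating a Taylor polynomial of $a$ in the chart $x_l=1$, we find a germ $\tilde a$ of $\cO(t-j)$ such that $\partial\tilde a/\partial x_i\equiv a$ modulo as high a power of $\mathfrak m_q$ as we wish.

Since $H^1(\cB_{j-1}(t))=0$, some $\sigma\in H^0(\cB_j(t))$ is congruent modulo $\cB_{j-1}(t)$ to $\tilde a\,p$ at $q$ and to $0$ elsewhere. By Lemma \ref{lem:diff}, there is then a form whose class in $(\cB_{j+1}/\cB_j)(t)$ is that of $y\,a\,p$ at $q$ and is $0$ elsewhere. So every section of $\cB_{j+1}(t)$ differs from a form by a section of $\cB_j(t)$, and $(\mathrm P_{j+1,t})$ follows.

As $\cB_j/\cB_{j-1}$ has finite support, $H^1(\cB_j(t))=0$. Thus all the hypotheses hold with $j+1$ in place of $j$. We conclude by induction, because $\cB_j=\cB$ for large $j$.
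\end{proof}

In \S5 we need a variant in which $\cB/\cB_{j-1}$ may have positive-dimensional support.

\begin{proposition}\label{prop:euler}
Assume $(\mathrm P_{j,t})$, with $j\le n+t$. Suppose that $\cB_j$ has a subsheaf $\cB'$ of finite colength such that $V\cdot\cB'\subset\cB_j(1)$ and $H^1(\cB'(t-1))=0$. Then $(\mathrm P_{j+1,t})$ holds.
\end{proposition}

\begin{proof}
Let $s\in H^0(\cB_j(t-1))$ and $y\in V$. Apply Lemma \ref{lem:diff} to $\sigma=x_is$ with the index $i$, and sum over $i$. For $a$ homogeneous of degree $t-1-j$, Euler's formula gives
\[
\sum_{i=0}^{n+1}\frac{\partial(x_ia)}{\partial x_i}=(n+1+t-j)\,a .
\]
So some form is congruent to $(n+1+t-j)\,ys$ modulo $\cB_j(t)$. By $(\mathrm P_{j,t})$, the section $ys$ is itself the restriction of a form.

Multiplication gives a surjection
\[
V\otimes(\cB_j/\cB')(t-1)\longrightarrow(\cB_{j+1}/\cB_j)(t)
\]
of sheaves with finite support. Every section of $(\cB_j/\cB')(t-1)$ lifts to $\cB_j(t-1)$. Hence the products $ys$ and the sections of $\cB_j(t)$ together span $H^0(\cB_{j+1}(t))$.
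\end{proof}

\section{Castelnuovo regularity for arbitrary isolated singularities}

The bound depends only on the fibers of $\pi$ that lie in the smooth locus.

\begin{theorem}\label{thm:general}
Let $\nu\ge4$ be an integer with the following property for a general center: for each $\mu\ge4$, the set of points of $P\setminus\Sigma$ whose fiber has length $\mu$ has dimension at most $\nu-\mu$, and is empty if $\mu>\nu$. Then
\[
\reg(X)\le d-e+1+\binom{\nu-2}{2}.
\]
\end{theorem}

\begin{proof}
Put $m=\nu-2$. Let $F=F_2\oplus\cO(-3)\oplus\dots\oplus\cO(-m)$, where $\cO(-i)$ is mapped to $\cB$ by a general form $f_i\in S_i$. For $m=2$ this means $F=F_2$.

We claim that $Q$ has finite support. Let $\Gamma$ be the fiber over $q\notin\Sigma$, and let $\mu$ be its length. Let $W_i\subset H^0(\cO_\Gamma)$ be the image of $\cB_i$. These spaces increase strictly until they fill $H^0(\cO_\Gamma)$, so $\dim W_i\ge\min\{\mu,i+1\}$. The point $q$ lies in $\Supp Q$ exactly when some nonzero functional $\theta$ on $H^0(\cO_\Gamma)$ kills $W_2$ and $f_3,\dots,f_m$.

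Fix $\mu$ and $i$ with $3\le i\le\mu-1$. Consider the pairs $(q,[\theta])$ for which $\theta$ kills $W_{i-1}$ but not $W_i$. They form a family of dimension at most
\[
(\nu-\mu)+(\mu-i-1)=m-i+1 .
\]
Each pair imposes $m-i+1$ independent conditions on $(f_i,\dots,f_m)$. For general forms only finitely many pairs survive, and the claim follows.

By \eqref{eq:c} we have $c=d-e-1+\binom{m-1}{2}$. Put
\[
t=c+m=d-e+\binom m2 .
\]
The ideal $J$ has finite colength, and $\cB_{m+1}/\cB_F$ is a quotient of $S_{m+1}\otimes(\cO/J)(-m-1)$. Since $t-m-1=c-1$, Lemma \ref{lem:main}(a) shows that every section of $(\cB_{m+1}/\cB_F)(t)$ is the class of a form. With Lemma \ref{lem:main}(c), this gives $(\mathrm P_{m+1,t})$.

Moreover $\cB_F\subset\cB_m$. So $\cB/\cB_m$ has finite support, and $H^1(\cB_m(t))=0$ by Lemma \ref{lem:main}(b). By Proposition \ref{prop:finite}, $X$ is $t$-normal. By Lemma \ref{lem:main}(c), $\cO_X$ is $t$-regular.
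\end{proof}

For $3\le n\le14$, Theorem \ref{thm:mather} allows us to take $\nu=n+1$. For any $n$, Proposition \ref{prop:length} allows $\nu=(n+1)^n+n$, because $\pi(X)$ has dimension $n$. This proves part (iii) of the Theorem, and with it the first statements of (i) and (ii).

\section{Cohen--Macaulay varieties of dimensions 3 and 4}

Now let $X$ be locally Cohen--Macaulay, with $n=3$ or $n=4$. We use fewer generators than in \S4, so that the cokernel may be supported on a curve, and we estimate degrees on this curve. Put
\[
j=n-2,\qquad F=F_j .
\]
The symbols $G$, $\rho$, $J$ and $Q=\cB/\cB_j$ refer to this $F$, and $c=d-e-1$.

A fiber that is not $j$-normal has length at least $j+2=n$. So $\dim\Supp Q\le1$ by Theorem \ref{thm:mather}. Over a general point of a curve in $\Supp Q$, the fiber consists of $n$ distinct points. They are collinear, since the fiber is not $(n-2)$-normal. The $n$ branches of $\pi(X)$ meet transversally there. Any $n-1$ of the points can be separated by forms of degree $j$, so the equation of each branch annihilates $Q$. Hence $Q$ has length one at the generic point of the curve.

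Since $\cB$ is Cohen--Macaulay, it has a resolution $0\to K_1\to K\to\cB\to0$ by vector bundles, and we can choose it so that $F\to\cB$ lifts to $K$. We get a map $\varphi:U=K_1\oplus F\to K$ with
\[
\operatorname{Coker}\varphi=Q,\qquad\operatorname{Coker}\varphi^*=G(2).
\]
The ideal $J$ is generated by the maximal minors of $\varphi$. Let $\kappa$ be the rank of $K$, and set
\[
\cD=\Lambda^{\rho+1}G ,
\]
a sheaf supported on $\Supp Q$.

Let $b\in S^{j+1}(V)$, and lift it to a section of $K(j+1)$. Let $J_b\supset J$ be the ideal belonging to the admissible bundle $F\oplus\cO(-j-1)$ obtained by adjoining $b$. It is generated by $J$ and by the minors $\det(b,\varphi u_1,\dots,\varphi u_{\kappa-1})$. Use the identification $\Lambda^{\kappa-1}U\otimes\det K^{-1}=(\Lambda^{\rho+1}U^*)(-c-2\rho)$. The elements of $\varphi^*K^*\wedge\Lambda^\rho U^*$ give minors that lie in $J$, so we obtain a surjection
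\begin{equation}\label{eq:hb}
h_b:\cD(1-j-c)\longrightarrow J_b/J\subset\cO/J .
\end{equation}
Locally, $h_b$ depends $\cO$-linearly on the class of $b$ in $Q$.

Let $g:T\to P$ be the normalization of an irreducible curve in $\Supp Q$. The line through the fiber over a general point of $T$ meets $\Lambda$ in one point. This defines a morphism $\lambda:T\to\Lambda$. Put
\[
H=g^*\cO(1),\qquad M=\lambda^*\cO_\Lambda(1).
\]

\begin{lemma}\label{lem:curve}
\begin{enumerate}
\item[(a)] $g^*Q/\mathrm{torsion}\simeq(M\otimes H^{-1})^{j+1}$, and the class of $b\in S^{j+1}(V)$ corresponds to $b(\lambda)$.
\item[(b)] $\deg M\le\deg H$. If $n=4$, then $M$ is trivial.
\item[(c)] There is a map from $g^*\cExt^n(\cD,\cO)$ to a direct sum of copies of $(M^{j+1}\otimes H^{1-j})^n$ that is injective at the generic point of $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lines through the fibers extend to a $\PP^1$-bundle over $T$. Every limit line meets $X$, so it is not contained in $\Lambda$. Removing the section $\lambda$ leaves a bundle of affine lines, whose translations form the line bundle $H\otimes M^{-1}$. The closure $\Gamma$ of the family of $j+2$ points maps to $X$. It therefore lies in this affine bundle, and it is finite and flat of degree $j+2$ over $T$.

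The functions on $\Gamma$ are the polynomials of degree at most $j+1$ along the affine lines. The sheaf $\cB_j$ maps to those of degree at most $j$. Taking leading coefficients gives a map $g^*Q\to(M\otimes H^{-1})^{j+1}$. It sends $b$ to $b(\lambda)$, so it is onto. As $g^*Q$ has rank one, (a) follows.

The discriminant of $\Gamma\to T$ is a nonzero section of $(H\otimes M^{-1})^{(j+2)(j+1)}$. Hence $\deg M\le\deg H$. Suppose that $n=4$ and that $\lambda$ is not constant. A general hyperplane $\Lambda'\subset\Lambda$ then contains the image of a general point of $T$. So the general projection $X\to\PP^6$ with center $\Lambda'$ has four distinct smooth points in one fiber. This contradicts Theorem \ref{thm:mather}(a), since $4\cdot2>6$. Thus (b) holds.

For (c), let $C^\bullet$ be the $(\rho+1)$-st exterior power of the complex $[U(2)\to K(2)]$, placed in degrees $0$ and $1$. Its terms are
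\[
C^i=\Lambda^{\rho+1-i}(U(2))\otimes S^i(K(2)).
\]
The dual complex has zeroth homology $\cD$. It is exact outside $\Supp Q$, where $\ker\varphi$ is a subbundle of rank $\rho$. So all its homology sheaves have codimension at least $n$, and
\[
\cExt^n(\cD,\cO)=\mathcal H^n(C^\bullet).
\]

Consider the natural map $g^*\mathcal H^n(C^\bullet)\to\mathcal H^n(g^*C^\bullet)$. Let $R$ be the local ring of $P$ at the generic point of $g(T)$. Over $R$ the cokernel of $\varphi$ is the residue field. So, up to a contractible summand, $\varphi$ is the sum of a free module in degree $0$ and the map $R^n\to R$ given by a regular system of parameters. It follows that $\mathcal H^n(C^\bullet)\otimes R$ is the top cohomology of the Koszul complex on these parameters. The natural map is therefore injective at the generic point of $T$.

On the smooth curve $T$, a complex is quasi-isomorphic to the sum of its cohomology sheaves. Let $\cK$ be the kernel of $g^*U(2)\to g^*K(2)$. By (a), the cokernel modulo torsion is $L=M^{j+1}\otimes H^{1-j}$. Exterior powers respect quasi-isomorphisms in characteristic zero, so
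\[
\mathcal H^n(g^*C^\bullet)/\mathrm{torsion}\simeq\Lambda^{\rho+1-n}\cK\otimes L^n .
\]
Finally $\cK=(g^*G)^*$ is a subsheaf of a trivial bundle, because $G$ is globally generated by Lemma \ref{lem:Greg}. This proves (c).
\end{proof}

We use Serre duality in the following form. If a sheaf $\cG$ on $P$ has support of dimension at most $1$, then
\begin{equation}\label{eq:serre}
H^1(\cG)^*=H^0\bigl(\cExt^n(\cG,\cO)(-n-2)\bigr).
\end{equation}
The sheaf $\cExt^n(\cG,\cO)$ has no sections with finite support. So a nonzero element of \eqref{eq:serre} is nonzero at the generic point of some curve.

\begin{theorem}\label{thm:three}
A locally Cohen--Macaulay threefold with isolated singularities satisfies $\reg(X)\le d-e+1$.
\end{theorem}

\begin{proof}
Here $j=1$. Put $t=d-e=c+1$. The sheaf $\cB/\cB_2$ has finite support by Theorem \ref{thm:mather}, and $F_2$ has the same invariant $c$ as $F_1$. Lemma \ref{lem:main}, applied to $F_2$, shows that $\cO_X$ is $t$-regular, that $(\mathrm P_{2,t})$ holds, and that $H^1(\cB_2(t))=0$. By Proposition \ref{prop:finite}, it remains to prove $(\mathrm P_{3,t})$.

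Let
\[
\cB'=\cB_1+\sum_{b,b'\in S^2(V)}J_b(-2)\cdot b'\ \subset\ \cB_2 .
\]
We have $J_b\cB\subset\cB_2$ by Lemma \ref{lem:main}(a), so $V\cdot\cB'\subset\cB_2(1)$. If $b(\lambda)$ is not identically zero on any curve in $\Supp Q$, then $J_b$ has finite colength. Hence $\cB'$ has finite colength in $\cB_2$. By Proposition \ref{prop:euler}, it suffices to show that $H^1(\cB'(c))=0$. Lemma \ref{lem:main}(b) gives $H^1(\cB_1(c))=0$. We are reduced to proving that $H^1(\cG(c))=0$, where $\cG=\cB'/\cB_1\subset Q$.

Suppose not. By \eqref{eq:serre} there is a section $\chi$ of $\cExt^3(\cG,\cO)(-c-5)$ that is nonzero at the generic point of some curve $g(T)$. For $b,b'\in S^2(V)$, \eqref{eq:hb} gives a map
\[
\cD(-c-2)\to\cG,\qquad\delta\mapsto h_b(\delta)\,b' .
\]
Pull $\chi$ back by this map to a section of $\cExt^3(\cD,\cO)(-3)$, and apply Lemma \ref{lem:curve}(c). The result is a section $\chi_{b,b'}$ of a direct sum of copies of $M^6\otimes H^{-3}$.

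At the generic point, the map $\delta\mapsto h_b(\delta)b'$ is a fixed surjection multiplied by $b(\lambda)b'(\lambda)$. Therefore
\[
\chi_{b,b'}=b(\lambda)\,b'(\lambda)\,\chi_0 ,
\]
where $\chi_0$ is a nonzero rational section of a direct sum of copies of $M^2\otimes H^{-3}$, independent of $b$ and $b'$. The sections $b(\lambda)b'(\lambda)$ of $M^4$ have no common zero, so $\chi_0$ is regular. This is impossible, since $\deg(M^2\otimes H^{-3})\le-\deg H<0$ by Lemma \ref{lem:curve}(b).
\end{proof}

\begin{theorem}\label{thm:four}
A locally Cohen--Macaulay fourfold with isolated singularities satisfies $\reg(X)\le d-e+2$.
\end{theorem}

\begin{proof}
Here $j=2$, and $M$ is trivial on every curve $T$. By \eqref{eq:serre} and Lemma \ref{lem:curve}(c), a nonzero element of $H^1(\cD(-s))^*$ would give a nonzero section of $H^{s-10}$ on some $T$. Thus
\begin{equation}\label{eq:D}
H^1(\cD(-s))=0\qquad\text{for } s\le9 .
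\end{equation}
The same vanishing holds for every quotient of $\cD(-s)$, as its support has dimension at most $1$.

Choose $b\in S^3(V)$ with $b(\lambda)\ne0$ on every $T$, and let $F^+=F_2\oplus\cO(-3)$ be obtained by adjoining $b$. Then $\cB/\cB_{F^+}$ has finite support, the invariant \eqref{eq:c} of $F^+$ is $c+1$, and its ideal is $J_b$. Put $t=c+2=d-e+1$. By Lemma \ref{lem:main}, $\cO_X$ is $t$-regular, every section of $\cB_{F^+}(t)$ is the restriction of a form, and $H^1(\cB_{F^+}(t))=0$. Consequently $H^1(\cB_3(t))=0$.

By \eqref{eq:hb}, $(J_b/J)(c-1)$ is a quotient of $\cD(-2)$. From Lemma \ref{lem:main}(a) and \eqref{eq:D} we get $H^1(J_b(t-3))=0$. Since $\cB_3/\cB_{F^+}$ is a quotient of the sheaf $S_3\otimes(\cO/J_b)(-3)$, which has finite support, $(\mathrm P_{3,t})$ follows.

Next let $\cB'=\cB_2+J_b(-3)\cdot b$. It has finite colength in $\cB_3$. Also $V\cdot\cB'\subset\cB_3(1)$, because $J_b\cB\subset\cB_3$. The sheaf $(\cB'/\cB_2)(t-1)$ is a quotient of $\cD(-3)$, and $H^1(\cB_2(t-1))=0$ by Lemma \ref{lem:main}(b). Hence $H^1(\cB'(t-1))=0$, and Proposition \ref{prop:euler} gives $(\mathrm P_{4,t})$. By Proposition \ref{prop:finite}, $X$ is $t$-normal.
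\end{proof}

This completes the proof of the Theorem.

\begin{remark}\label{rem:rational}
Theorem \ref{thm:three} remains true for a locally Cohen--Macaulay threefold whose singularities are rational outside a finite set. Indeed, $f_*\omega_{\widetilde X}$ still has finite colength in $\omega_X$, so Lemma \ref{lem:kodaira} holds. The sheaves $E$ and $G$ are locally free outside $\Supp Q$, because $\cB$ is Cohen--Macaulay.

Let $p$ be a general point of a singular curve. The fiber of $\pi$ through $p$ is supported at $p$. It is contained in a general zero-dimensional linear section of a rational surface singularity. Such a singularity has minimal multiplicity \cite{A}, so the maximal ideal of the fiber has square zero, and the fiber is $1$-normal. Thus $\Supp(\cB/\cB_1)$ meets $\Sigma$ in a finite set, and the proof goes through unchanged. This lowers the bound of \cite{NP} by one, under a weaker hypothesis.
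\end{remark}

\begin{thebibliography}{CCG}

\bibitem[A]{A} M.~Artin, \emph{On isolated rational singularities of surfaces}, Amer. J. Math. \textbf{88} (1966).

\bibitem[BE]{BE} R.~Beheshti and D.~Eisenbud, \emph{Fibers of generic projections}, Compos. Math. \textbf{146} (2010).

\bibitem[BEL]{BEL} A.~Bertram, L.~Ein and R.~Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem[CCG]{CCG} L.~Chiantini, N.~Chiarli and S.~Greco, \emph{Bounding Castelnuovo--Mumford regularity for varieties with good general projections}, J. Pure Appl. Algebra \textbf{152} (2000).

\bibitem[EG]{EG} D.~Eisenbud and S.~Goto, \emph{Linear free resolutions and minimal multiplicity}, J. Algebra \textbf{88} (1984).

\bibitem[G]{G} V.~Greenberg, Ph.D. thesis, Columbia University, 1987.

\bibitem[GLP]{GLP} L.~Gruson, R.~Lazarsfeld and C.~Peskine, \emph{On a theorem of Castelnuovo, and the equations defining space curves}, Invent. Math. \textbf{72} (1983).

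\bibitem[Gr]{Gr} M.~Green, \emph{Generic initial ideals}, in: Six Lectures on Commutative Algebra, Progr. Math. 166, Birkh\"auser, 1998.

\bibitem[HK]{HK} J.~I.~Han and S.~Kwak, \emph{Surface counterexamples to the Eisenbud--Goto conjecture}, Trans. Amer. Math. Soc. (2024).

\bibitem[K1]{K1} S.~Kwak, \emph{Castelnuovo regularity for smooth subvarieties of dimensions 3 and 4}, J. Algebraic Geom. \textbf{7} (1998); arXiv:math/9802013.

\bibitem[K2]{K2} S.~Kwak, \emph{Generic projection methods and Castelnuovo regularity of projective varieties}, arXiv:math/9804114.

\bibitem[KP]{KP} S.~Kwak and J.~Park, \emph{A bound for Castelnuovo--Mumford regularity by double point divisors}, Adv. Math. \textbf{364} (2020).

\bibitem[L1]{L1} R.~Lazarsfeld, \emph{A sharp Castelnuovo bound for smooth surfaces}, Duke Math. J. \textbf{55} (1987).

\bibitem[L2]{L2} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

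\bibitem[Ma1]{Ma1} J.~Mather, \emph{Generic projections}, Ann. of Math. \textbf{98} (1973).

\bibitem[Ma2]{Ma2} J.~Mather, \emph{Stable map-germs and algebraic geometry}, in: Manifolds -- Amsterdam 1970, Lecture Notes in Math. 197, Springer, 1971.

\bibitem[MP]{MP} J.~McCullough and I.~Peeva, \emph{Counterexamples to the Eisenbud--Goto regularity conjecture}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[N]{N} W.~Niu, \emph{Castelnuovo--Mumford regularity bounds for singular surfaces}, Math. Z. \textbf{280} (2015).

\bibitem[NP]{NP} W.~Niu and J.~Park, \emph{A Castelnuovo--Mumford regularity bound for threefolds with rational singularities}, Adv. Math. (2022); arXiv:2203.04601.

\bibitem[P]{P} H.~Pinkham, \emph{A Castelnuovo bound for smooth surfaces}, Invent. Math. \textbf{83} (1986).

\bibitem[R]{R} Z.~Ran, \emph{On the size and local equations of fibres of general projections}, arXiv:2205.06751.

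\bibitem[T]{T} B.~Teissier, \emph{The hunting of invariants in the geometry of discriminants}, in: Real and Complex Singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.

\end{thebibliography}

\end{document}
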